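\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\val}{\operatorname{val}}

\title{A cubic lower bound for the genus of curves\\ on very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every curve on a very general principally polarized abelian variety of dimension $n$ has geometric genus at least $cn^3$, where $c>0$ is an absolute constant. This improves the order of Pirola's quadratic bound, and it holds in every characteristic. More generally, suppose that an abelian variety over a valued field has toric rank $n$ and that the values of its monodromy pairing span a $\Q$-vector space of dimension $m$. Then it is not a quotient of a Jacobian of dimension less than $cm^2/n$. The proof combines a conservation law for Pl\"ucker vectors on the dual graph of a degenerate curve with an isoperimetric argument.
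\end{abstract}

\section*{Introduction}

Let $A$ be an abelian variety of dimension $n$ over an algebraically closed field $k$. It is a quotient of the Jacobian of some smooth connected projective curve. Equivalently, its rational motive $\mathfrak h_1(A)$ is a direct summand of the motive of a curve. A classical problem, studied by Bardelli, Ciliberto and Verra \cite{BCV} and by Pirola \cite{Pirola}, asks how large the genus of such a curve must be when $A$ is very general.

We say that a principally polarized abelian variety of dimension $n$ is \emph{generic} if its moduli point has transcendence degree $n(n+1)/2$ over the prime field. If $k$ is uncountable, a very general one is generic. Write $\gamma(n)$ for the least geometric genus of a curve on a generic complex abelian variety of dimension $n$. The following is known.
\begin{itemize}
\item $\gamma(n)=n$ for $n\le 3$.
\item $\gamma(n)\ge n(n-1)/2+1$ for $n\geq 4$, by \cite{Pirola}.
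\item Equality holds for $n=4$ and $n=5$, thanks to Prym varieties; see \cite{BCV}.
\end{itemize}
Related results were obtained by Marcucci \cite{Marcucci} for curves on very general Jacobians, and by de Gaay Fortman and Schreieder \cite{dGFS} for powers of abelian varieties. Recent questions on this invariant can be found in \cite[\S5]{Problems}.

Pirola's bound has the same order of magnitude as the one given by the count of parameters, $n(n+1)/2\le 3g-3$. To our knowledge no bound of higher order was available, so that it was open whether $\gamma(n)=O(n^2)$. We show that this is not so.

\begin{maintheorem}\label{thm:generic}
Let $A$ be a generic principally polarized abelian variety of dimension $n$ over an algebraically closed field of any characteristic. If a smooth connected projective curve of genus $g$ has a non-constant morphism to $A$, then
$$g\ \ge\ \frac{n^3}{2\cdot 10^5}.$$
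\end{maintheorem}

Over $\C$, a very general abelian variety with a polarization of any given type is isogenous to a generic principally polarized one, so the same bound holds for it.

We do not determine the order of growth of $\gamma(n)$. Complete intersections of divisors in $|3\Theta|$ have genus $1+\frac12(n-1)3^nn!$, and we do not know whether $\gamma(n)$ is bounded by a polynomial. Nor have we tried to optimize the constant: Theorem \ref{thm:generic} improves on Pirola's bound only for large $n$.

\medskip

Theorem \ref{thm:generic} is proved by degeneration, and the argument applies to any abelian variety over a valued field. Let $K$ be algebraically closed and complete for a non-trivial real valuation. A polarized abelian variety $A$ over $K$ has a period lattice, whose rank is the \emph{toric rank} of $A$. This lattice carries a real-valued \emph{monodromy pairing}, recalled in \S\ref{sec:unif}.

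\begin{maintheorem}\label{thm:valued}
Let $A$ be an abelian variety over $K$ of toric rank $n$, and let $m$ be the dimension of the $\Q$-vector space spanned by the values of its monodromy pairing. If $A$ is a quotient of the Jacobian of a curve of genus $g$, then $m^2\le 2\cdot 10^5\, ng$.
\end{maintheorem}

The count of parameters corresponds here to the inequality $m\le 3g-3$. Theorem \ref{thm:valued} gains a factor of order $m/n$ over it.

The monodromy pairing of a Jacobian is computed on a graph, and the core of the paper is a statement about graphs. All our graphs are finite and may have loops and multiple edges. Let $\Gamma$ be a connected graph with oriented edges, let $L$ be a finite dimensional $\Q$-vector space, and give each edge $e$ a \emph{length} $\ell_e\in L$. For cycles $z=\sum z_ee$ and $z'=\sum z'_ee$ in $H_1(\Gamma,\Q)$ we put
$$\langle z,z'\rangle=\sum_e z_ez'_e\,\ell_e\ \in L.$$

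\begin{maintheorem}\label{thm:graph}
Assume that $H_1(\Gamma,\Q)=V\oplus W$ with $\langle V,W\rangle=0$. Let $g=\dim H_1(\Gamma,\Q)$, let $n=\dim V$, and let $m$ be the dimension of the subspace of $L$ spanned by $\langle V,V\rangle$. Then $m^2\le 2\cdot 10^5\,ng$.
\end{maintheorem}

Here is the idea of the proof. The orthogonal splitting allows us to attach to each edge a decomposable vector in $\bigwedge^{n-1}(V\oplus L)$, in such a way that these vectors add up to zero at each vertex. Graphs carrying such data, which we call networks, can be simplified by splitting vertices and by contracting subgraphs. We take a network for which the sum of the squares of the degrees is least. It satisfies an isoperimetric inequality, so its balls grow quadratically up to a radius of order $m/n$. If $g$ were small, a few balls would therefore cover the network, and the pairing on $V$ would take its values in too small a subspace of $L$.

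Several ingredients have antecedents. Graphs of degenerate curves were used to study cycles on abelian varieties by Zharkov \cite{Zharkov} and by Engel, de Gaay Fortman and Schreieder \cite{EdGFS}. Our decomposable vectors are combinatorial analogues of the adjoint forms of Collino and Pirola \cite{CP} and of their higher versions in \cite{Voisin}. Deriving the growth of balls from minimality is an idea of Gromov \cite{Gromov}.

\medskip

The first section contains the linear algebra we need. Networks are introduced in the second section, and Theorem \ref{thm:graph} is proved in the third. The fourth section deduces Theorems \ref{thm:valued} and \ref{thm:generic}.

\section{Linear relations among decomposable vectors}

In the first three sections, vector spaces are finite dimensional over $\Q$. The \emph{support} of a non-zero decomposable vector $u_1\wedge\dots\wedge u_k$ is the span of $u_1,\dots,u_k$. We write $\iota_\lambda$ for contraction with a linear form $\lambda$. A relation $\omega_1+\dots+\omega_s=0$ is \emph{irreducible} if no proper non-empty subsum vanishes.

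The next lemma is a form of a result of Bastianelli and Picco \cite{BP} on the Cayley--Bacharach condition in Grassmannians. We include a proof.

\begin{lemma}\label{lem:span}
Let $k\ge1$ and let $\omega_1+\dots+\omega_s=0$ be an irreducible relation among non-zero decomposable $k$-vectors, with supports $U_1,\dots,U_s$. Then
$$\dim(U_1+\dots+U_s)\le k+s-2.$$
\end{lemma}

\begin{proof}
Put $M=\sum U_i$. We argue by induction on $k$, the case $k=1$ being clear. Let $k\ge2$. For general $\lambda\in M^\vee$, the vector $\iota_\lambda\omega_i$ is non-zero and decomposable, with support $U_i\cap\ker\lambda$. The relation $\sum\iota_\lambda\omega_i=0$ is irreducible, because a non-zero $k$-vector has non-zero contraction with a general form. By induction, $M_\lambda:=\sum(U_i\cap\ker\lambda)$ has dimension at most $k+s-3$. It is therefore enough to show that $M_\lambda=\ker\lambda$ for general $\lambda$.

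Suppose not. For general $\lambda$ there is then a form $\mu$ which vanishes on $M_\lambda$ and is not proportional to $\lambda$. In other words, the linear system
\begin{equation}\label{eq:system}
\mu|_{U_i}=c_i\,\lambda|_{U_i}\qquad(1\le i\le s)
\end{equation}
has a solution $(\mu,c_1,\dots,c_s)$ in which the $c_i$ are not all equal. Solving the system over the function field of $M^\vee$, we may take $\mu$ and the $c_i$ to be rational functions of $\lambda$.

Fix a general $\lambda$, and let $T\in\operatorname{End}(M)$ be the transpose of the differential $d\mu:M^\vee\to M^\vee$ at $\lambda$. Differentiate \eqref{eq:system} in a direction $\lambda'$ and evaluate at $x\in U_i\cap\ker\lambda$. This gives $\lambda'(Tx)=c_i\lambda'(x)$ for all $\lambda'$. Hence $U_i\cap\ker\lambda$ lies in the eigenspace $E_{c_i}$ of $T$. As $k-1\ge1$, the subspaces $\bigwedge^{k-1}E_c$ for distinct eigenvalues $c$ are linearly independent. So the sum of the $\iota_\lambda\omega_i$ over those $i$ with $c_i=c_1$ is zero, which contradicts irreducibility.
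\end{proof}

\paragraph{The vectors $\omega(a,f)$.}
Let $V$ and $L$ be vector spaces with $n=\dim V\ge2$, and fix a generator $\nu$ of $\bigwedge^nV$. For $f\in\Hom(V,L)$, let $j_f:V\to V\oplus L$ be the map $v\mapsto(v,f(v))$. For $a\in V^\vee$ we define
$$\omega(a,f):=\big(\textstyle\bigwedge^{n-1}j_f\big)(\iota_a\nu)\ \in\ \bigwedge^{n-1}(V\oplus L).$$
These vectors have the following properties.
\begin{itemize}
\item[(i)] $\omega(a,f)$ is linear in $a$, and its projection to $\bigwedge^{n-1}V$ is $\iota_a\nu$.
\item[(ii)] If $a\ne0$, then $\omega(a,f)$ is non-zero and decomposable with support $j_f(\ker a)$. It depends on $f$ only through $f|_{\ker a}$.
\item[(iii)] For $p\in\Hom(V,L)$, the automorphism $(v,l)\mapsto(v,l+p(v))$ of $V\oplus L$ takes $\omega(a,f)$ to $\omega(a,f+p)$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $\sum_{i=1}^s\omega(a_i,f_i)=0$ be an irreducible relation with all $a_i\ne0$. Then there is a subspace of $L$ of dimension at most $2s$ which contains the images of all the maps $f_i-f_j$.
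\end{lemma}

\begin{proof}
By Lemma \ref{lem:span}, the space $M=\sum j_{f_i}(\ker a_i)$ has dimension at most $n+s-3$. Its projection to $V$ has dimension at least $n-1$, so $L_0:=M\cap L$ has dimension at most $s-2$. Choose $F\in\Hom(V,L)$ such that $j_F$ maps this projection into $M$. Then $f_i-F$ maps the hyperplane $\ker a_i$ into $L_0$. Adding to $L_0$ at most one vector for each $i$, we obtain a subspace which contains the images of all the $f_i-F$.
\end{proof}

\section{Networks}

\subsection{Setup}\label{sec:setup}

We keep the notation of Theorem \ref{thm:graph} and assume that $n\ge2$. Define
$$q:V\to\Hom(V,L),\qquad q(v)=\langle v,\cdot\,\rangle|_V,$$
and put $P=q(V)$. Thus $\dim P\le n$, and the images of the elements of $P$ span a subspace of $L$ of dimension $m$.

Each edge of a graph consists of two half-edges $h$ and $\bar h$. We write $h\in x$ if $h$ is attached to the vertex $x$, and $\deg x$ for the number of such half-edges. We also view $h$ as the oriented edge which starts at $x$. Isolated vertices are always discarded.

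\begin{definition}
A \emph{network} is a graph $N$, not necessarily connected, together with a non-zero form $a_h\in V^\vee$ and a map $f_h\in\Hom(V,L)$ for each half-edge $h$, such that
\begin{itemize}
\item[(N1)] $a_{\bar h}=-a_h$ and $f_h-f_{\bar h}\in P$ for every $h$;
\item[(N2)] $\sum_{h\in x}\omega(a_h,f_h)=0$ for every vertex $x$;
\item[(N3)] $\sum_h a_h(v)f_h=q(v)$ for every $v\in V$, the sum being over all half-edges.
\end{itemize}
The \emph{weight} of a set $B$ of vertices is $w(B)=\sum_{x\in B}(\deg x)^2$. The weight $w(N)$ of the network is that of its whole set of vertices.
\end{definition}

By (N2) and (i), every vertex $x$ satisfies
\begin{equation}\label{eq:balance}
\sum_{h\in x}a_h=0.
\end{equation}
The $P$-valued $1$-cochain $h\mapsto f_h-f_{\bar h}$ defines a linear map
$$\hol:H_1(N,\Q)\to P,$$
which we call the \emph{holonomy}.

\begin{lemma}\label{lem:onto}
The holonomy of a network is surjective.
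\end{lemma}

\begin{proof}
Let $v\in V$. By (N1) and \eqref{eq:balance}, the chain with coefficient $a_h(v)$ on the oriented edge $h$ is a cycle. Its holonomy is the sum over the edges $\{h,\bar h\}$ of $a_h(v)(f_h-f_{\bar h})$, and this is $q(v)$ by (N3).
\end{proof}

\subsection{The network attached to an orthogonal splitting}

The following proposition is the only place where the complement $W$ is used.

\begin{proposition}\label{prop:exists}
There is a network of weight at most $18g$.
\end{proposition}

\begin{proof}
We first make $\Gamma$ trivalent. Remove leaves repeatedly. Merge the two edges at each bivalent vertex, adding their lengths. Then split the vertices of degree at least $4$ by inserting edges of length $0$. None of these operations changes $H_1(\Gamma,\Q)$ or its pairing. Since $g\ge n\ge2$, we end with a trivalent graph, which has $2g-2$ vertices.

For an edge $e$, let $a_e\in V^\vee$ be the form $v\mapsto v_e$, and let $\delta_e\in\Hom(V,L)$ be the map $v\mapsto a_e(v)\ell_e$. If a cycle $z$ has component $v$ in $V$, then $\langle V,W\rangle=0$ gives
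\begin{equation}\label{eq:periods}
\sum_ez_e\delta_e=\langle z,\cdot\,\rangle|_V=q(v)\in P.
\end{equation}
Choose a rooted spanning tree. For a vertex $x$, let $F(x)\in\Hom(V,L)$ be the signed sum of the $\delta_e$ along the path in the tree from the root to $x$. If an edge $e$ goes from $x$ to $y$, with half-edges $h\in x$ and $\bar h\in y$, we put
$$(a_h,f_h)=(a_e,\,F(x)),\qquad(a_{\bar h},f_{\bar h})=(-a_e,\,F(y)-\delta_e).$$

Applying \eqref{eq:periods} to the cycle formed by $e$ and the tree, we get $F(x)+\delta_e-F(y)\in P$. This is (N1). As $\delta_e$ vanishes on $\ker a_e$, we have $\omega(a_h,f_h)=\omega(a_h,F(x))$ for every $h\in x$. The elements of $V$ are cycles, so $\sum_{h\in x}a_h=0$, and (N2) follows from (i). For the same reason the terms involving $F$ cancel in the sum in (N3). What remains is $\sum_ea_e(v)\delta_e=q(v)$.

Finally we delete the edges with $a_e=0$, which contribute nothing to (N2) and (N3). The result is a network of weight at most $9(2g-2)$.
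\end{proof}

\subsection{Minimal networks}

A network is \emph{minimal} if it has least weight among all networks for the given map $q$. Minimal networks exist by Proposition \ref{prop:exists}.

For a set $B$ of vertices, we write $\partial B$ for the number of edges with exactly one end in $B$. We say that $B$ is \emph{flat} if the holonomy vanishes on the first homology of the subgraph formed by $B$ and all the edges with both ends in $B$.

\begin{proposition}\label{prop:minimal}
Let $N$ be a minimal network.
\begin{enumerate}
\item There are subspaces $L_x\subset L$, one for each vertex $x$, with $\dim L_x\le2\deg x$ and with the following property. The holonomy of a closed path through the vertices $x_1,\dots,x_r$ has image in $L_{x_1}+\dots+L_{x_r}$.
\item Every flat set $B$ satisfies $w(B)\le(\partial B)^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The relation (N2) at each vertex is irreducible. Otherwise we could distribute the half-edges at that vertex between two new vertices, each satisfying (N2), and obtain a network of smaller weight. Let $L_x$ be the subspace given by Lemma \ref{lem:local} for the relation at $x$.

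Consider a closed path $h_1,\dots,h_r$, with indices modulo $r$, such that $h_i$ and $\bar h_{i-1}$ are attached to $x_i$. Its holonomy is
$$\sum_i(f_{h_i}-f_{\bar h_i})=\sum_i(f_{h_i}-f_{\bar h_{i-1}}),$$
and the $i$-th term on the right has image in $L_{x_i}$.

2. Given a vertex $x$ and $p\in P$, we may add $p$ to $f_h$ for all $h\in x$. This clearly preserves (N1). It preserves (N2) by (iii), and (N3) by \eqref{eq:balance}. It changes the cochain $f_h-f_{\bar h}$ by a coboundary, and every $P$-valued coboundary is obtained by a sequence of such changes. As $B$ is flat, we may therefore assume that $f_h=f_{\bar h}$ for every edge with both ends in $B$.

The two half-edges of such an edge now have opposite vectors $\omega$, and they make opposite contributions to (N3). Delete all these edges and merge the vertices of $B$ into one. Condition (N2) at the new vertex is the sum of the conditions (N2) at the vertices of $B$. We thus obtain a network of weight $w(N)-w(B)+(\partial B)^2$, and the claim follows by minimality.
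\end{proof}

\section{Proof of Theorem \ref{thm:graph}}

We keep the notation of \S\ref{sec:setup} and assume that $m>0$. In \S\ref{sec:growth} and \S\ref{sec:count} we also assume that
\begin{equation}\tag{$\ast$}\label{eq:star}
\text{every non-zero element of $P$ has rank greater than } \frac{m}{3n}.
\end{equation}
We fix a minimal network $N$, and we put $w=w(N)$ and $t=m/(24n)$. The \emph{total degree} of a set of vertices is the sum of their degrees.

\subsection{The growth of balls}\label{sec:growth}

The \emph{cost} of a path $x_0,\dots,x_r$ is $\sum_{i<r}\deg x_i$; the last vertex is not counted. Let $d(z,x)$ be the least cost of a path from $z$ to $x$, and put
$$B(z,r)=\{x:\ d(z,x)\le r\}.$$
A vertex is \emph{large} if its degree is greater than $t$. The ball $B(z,t)$ is \emph{regular} if it contains no large vertex.

\begin{lemma}\label{lem:growth}
A regular ball $B(z,t)$ has weight at least $t^2/4$.
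\end{lemma}

\begin{proof}
We first show that $B(z,t)$ is flat. It has a spanning tree made of paths of least cost from $z$. The vertices of each of these paths have total degree at most $2t$. So the vertices of each fundamental cycle of the tree in $B(z,t)$ have total degree at most $4t$. By Proposition \ref{prop:minimal}(1), the holonomy of such a cycle has rank at most $8t=m/(3n)$, and it vanishes by \eqref{eq:star}. Hence $B(z,t)$ is flat, and so is $B(z,r)$ for every $r\le t$.

Let $r$ be an integer with $0\le r\le t$. Say that a vertex $x$ is \emph{active at time $r$} if
$$d(z,x)\le r<d(z,x)+\deg x.$$
Let $\alpha(r)$ be the total degree of the vertices active at time $r$. Put $S(r)=\alpha(0)+\dots+\alpha(r)$ and $S(-1)=0$. We have $S(r)>0$, since $z$ is active at time $0$.

A vertex $x$ is active at no more than $\deg x$ integer times, so that
$$S(r)\le w(B(z,r)).$$
If an edge joins $x\in B(z,r)$ to $y\notin B(z,r)$, then $r<d(z,y)\le d(z,x)+\deg x$, so $x$ is active at time $r$. Hence $\partial B(z,r)\le\alpha(r)$. Proposition \ref{prop:minimal}(2) now gives
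$$S(r)-S(r-1)=\alpha(r)\ \ge\ \partial B(z,r)\ \ge\ \sqrt{w(B(z,r))}\ \ge\ \sqrt{S(r)}.$$
Dividing by $\sqrt{S(r)}+\sqrt{S(r-1)}\le2\sqrt{S(r)}$, we obtain $\sqrt{S(r)}-\sqrt{S(r-1)}\ge1/2$. Therefore
$$w(B(z,t))\ \ge\ S(\lfloor t\rfloor)\ \ge\ (\lfloor t\rfloor+1)^2/4\ \ge\ t^2/4.$$
\end{proof}

\subsection{A small subgraph carrying the holonomy}\label{sec:count}

\begin{lemma}\label{lem:subgraph}
There is a set $X$ of vertices, of total degree at most $28w/t+6tn$, such that $P$ is spanned by the holonomies of closed paths with all their vertices in $X$.
\end{lemma}

\begin{proof}
Choose a maximal family of pairwise disjoint regular balls $B(z,t)$. Let $Y$ consist of their centres and of all the large vertices. Each chosen ball has weight at least $t^2/4$ by Lemma \ref{lem:growth}, and its centre has degree at most $t$. Each large vertex $y$ lies outside these balls, has weight greater than $t^2$, and satisfies $\deg y\le(\deg y)^2/t$. It follows that
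\begin{equation}\label{eq:hubs}
|Y|\le\frac{4w}{t^2}\qquad\text{and}\qquad\sum_{y\in Y}\deg y\le\frac{4w}{t}.
\end{equation}

From every vertex $x$ there is a path to $Y$ of cost at most $3t$. This is clear if $B(x,t)$ contains a large vertex. Otherwise, by maximality, $B(x,t)$ meets a chosen ball $B(z,t)$ in some vertex $y$. Going from $x$ to $y$ and then from $y$ to $z$ costs at most $d(x,y)+\deg y+d(z,y)\le3t$.

For each $x\notin Y$, select the first edge of a path of least cost from $x$ to $Y$. The least cost of reaching $Y$ decreases strictly along a selected edge. So the selected edges form a spanning forest $\mathcal F$ of $N$, each of whose trees contains exactly one element of $Y$, its root. The path in $\mathcal F$ from any vertex to its root has cost at most $3t$.

By adding at most $|Y|$ edges, we extend $\mathcal F$ to a forest which contains a spanning tree of each connected component of $N$. The fundamental cycles of this larger forest form a basis of $H_1(N,\Q)$. By Lemma \ref{lem:onto}, we can choose at most $n$ of them whose holonomies span $P$. The chosen cycles are contained in the union of $\mathcal F$ and of a set $E$ of at most $|Y|+n$ further edges.

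Let $X$ consist of $Y$ and of the vertices on the paths in $\mathcal F$ from the ends of the edges of $E$ to their roots. A path in $\mathcal F$ between two such ends is contained in the union of their paths to the root. So all the vertices of the chosen cycles lie in $X$. By \eqref{eq:hubs}, the total degree of $X$ is at most
$$\frac{4w}{t}+2\cdot3t\,\Big(\frac{4w}{t^2}+n\Big)=\frac{28w}{t}+6tn.$$
\end{proof}

\begin{proposition}\label{prop:main}
If \eqref{eq:star} holds, then $m^2\le 48384\,ng$.
\end{proposition}

\begin{proof}
Take $X$ as in Lemma \ref{lem:subgraph}. By Proposition \ref{prop:minimal}(1), every element of $P$ has image in $\sum_{x\in X}L_x$. These images span a space of dimension $m$, so
$$m\ \le\ 2\sum_{x\in X}\deg x\ \le\ \frac{56w}{t}+12tn\ =\ \frac{56w}{t}+\frac m2.$$
Hence $w\ge mt/112=m^2/(2688\,n)$. On the other hand $w\le18g$ by Proposition \ref{prop:exists}.
\end{proof}

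\subsection{The general case}

We now prove Theorem \ref{thm:graph}. It is obvious if $m=0$ or $n\le1$, so we assume that $m>0$ and $n\ge2$.

The hypothesis $\langle V,W\rangle=0$ is preserved when $L$ is replaced by a quotient. As long as there is a vector $v\in V$ with $0<\rk q(v)\le m/(2n)$, we replace $L$ by its quotient by the image of $q(v)$. Here $m$ keeps its original value. Each step strictly enlarges $\ker q$, so there are at most $n$ steps. Each step lowers the dimension of the span of $\langle V,V\rangle$ by at most $m/(2n)$.

At the end, this span has dimension $m'$ with $m/2\le m'\le m$, and every non-zero element of $P$ has rank greater than $m/(2n)\ge m'/(3n)$. Proposition \ref{prop:main} applies, and it gives
$$m^2\le4m'^2\le193536\,ng.$$
This proves Theorem \ref{thm:graph}. \qed

\section{Curves on abelian varieties}

\subsection{The monodromy pairing}\label{sec:unif}

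Let $K$ be an algebraically closed field which is complete for a non-trivial valuation $\val:K^\times\to\R$. We use the following facts from the theory of non-archimedean uniformization; see \cite{BL} and \cite{BR}.

An abelian variety $A$ over $K$ is analytically a quotient $G/M_A$. Here $G$ is an extension of an abelian variety with good reduction by a torus, and $M_A$ is a lattice whose rank, the toric rank of $A$, is the dimension of the torus. There is a canonical pairing $[\ ,\ ]:M_A\times M_{A^\vee}\to\val(K^\times)$. A polarization $\lambda:A\to A^\vee$ gives the monodromy pairing $\langle x,y\rangle_\lambda=[x,\lambda(y)]$ on $M_A$, which is symmetric and positive definite.
\begin{itemize}
\item[(U1)] The lattice $M_A$ is functorial in $A$, and an isogeny induces an isomorphism after tensoring with $\Q$. The monodromy pairing is compatible with products, with pull-back of polarizations by isogenies, and with extension of the valued field $K$.
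\item[(U2)] Let $J$ be the Jacobian of a smooth connected projective curve over $K$, and let $\Gamma$ be the dual graph of a semistable reduction of the curve. Give the edge corresponding to a node $xy=c$ the length $\val(c)$. Then $M_J=H_1(\Gamma,\Z)$, and the monodromy pairing of the canonical polarization is $\sum_ez_ez'_e\ell_e$.
\item[(U3)] Let $(c_{ij})$ be a symmetric $n\times n$ matrix with entries in $K^\times$ such that $(\val c_{ij})$ is positive definite. The quotient of $\mathbf G_m^n$ by the subgroup generated by its columns is a principally polarized abelian variety. It has toric rank $n$ and monodromy pairing $(\val c_{ij})$.
\end{itemize}
The values of $\langle\ ,\ \rangle_\lambda$ and those of $[\ ,\ ]$ span the same $\Q$-vector space. Its dimension $m(A)$ is therefore independent of $\lambda$, and it is invariant under isogeny.

\subsection{Proof of Theorem \ref{thm:valued}}\label{sec:valued}

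Let $J$ be the Jacobian of a curve of genus $g$, and let $J\to A$ be surjective. By Poincar\'e's reducibility theorem, there is an isogeny $A'\times A''\to J$ such that $A'$ is isogenous to $A$ and the canonical polarization of $J$ pulls back to a product polarization. By (U1) and (U2) we get an orthogonal decomposition
$$H_1(\Gamma,\Q)=V\oplus W,\qquad V=M_{A'}\otimes\Q,\quad W=M_{A''}\otimes\Q.$$
Let $L\subset\R$ be the $\Q$-span of the lengths of the edges of $\Gamma$. Then $\dim V=n$, the span of $\langle V,V\rangle$ has dimension $m(A)=m$, and $\dim H_1(\Gamma,\Q)\le g$. We conclude by Theorem \ref{thm:graph}. \qed

\subsection{Proof of Theorem \ref{thm:generic}}

We may assume that $n\ge2$, and we put $m=n(n+1)/2$. Let $k_0$ be the algebraic closure of the prime field. Let $K$ be the field of Hahn series in a variable $\tau$, with real exponents and coefficients in $k_0$. It is algebraically closed and complete, and its valuation is trivial on $k_0$.

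Choose a positive definite real symmetric matrix $(Q_{ij})$ whose entries with $i\le j$ are linearly independent over $\Q$. Applying (U3) to $c_{ij}=\tau^{Q_{ij}}$, we obtain a principally polarized abelian variety $A_0$ over $K$, of dimension and toric rank $n$, with $m(A_0)=m$.

\begin{lemma}\label{lem:A0}
The abelian variety $A_0$ is simple and generic.
\end{lemma}

\begin{proof}
Suppose that $A_0$ is isogenous to a product of abelian varieties of dimensions $n_1,n_2>0$. Using a product polarization, we would get $m(A_0)\le\binom{n_1+1}{2}+\binom{n_2+1}{2}<m$. So $A_0$ is simple.

Let $F\subset K$ be the algebraic closure of the field of moduli of $A_0$. The polarized variety $A_0$ is defined over $F$. The valuation of $F$ is non-trivial, because $A_0$ does not have good reduction. We can therefore uniformize $A_0$ over the completion of $F$, and this shows that the $Q_{ij}$ lie in $\val(F^\times)$. Elements of $F$ whose valuations are linearly independent over $\Q$ are algebraically independent over $k_0$, since distinct monomials in them have distinct valuations. Hence $F$ has transcendence degree at least $m$, which is the dimension of the moduli space.
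\end{proof}

Let now $A$ be generic, and suppose that a curve of genus $g$ has a non-constant morphism to $A$. The moduli space of principally polarized abelian varieties of dimension $n$ is irreducible in every characteristic \cite[Chapter IV]{FC}. So $A$ and $A_0$ become isomorphic over a common algebraically closed extension of their ground fields. Spreading out the curve and the morphism over a $K$-variety and specializing to a general $K$-point, we find a smooth connected projective curve $C$ of genus $g$ over $K$ with a non-constant morphism to $A_0$. As $A_0$ is simple, it is a quotient of the Jacobian of $C$.

Let $V\subset H_1(\Gamma,\Q)$ and $L$ be as in \S\ref{sec:valued}. The map $\operatorname{Sym}^2V\to L$ given by the pairing has rank $m=\dim\operatorname{Sym}^2V$, so it is injective. Thus $q(v)$ has rank $n$ for every non-zero $v\in V$, and \eqref{eq:star} holds. Proposition \ref{prop:main} gives
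$$g\ \ge\ \frac{m^2}{48384\,n}\ =\ \frac{n(n+1)^2}{193536}\ \ge\ \frac{n^3}{2\cdot10^5}.$$
This proves Theorem \ref{thm:generic}. \qed

\end{document}
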